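\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\def\R{\mathbb{R}}
\def\Rp{\mathbb{R}^n_+}
\def\M{\mathbb{M}}
\def\pa{\partial}
\def\Q{\mathcal{Q}}
\def\C{\mathcal{C}}

\begin{document}
\title{\Large\bf Bol's isoperimetric inequality in all dimensions via a scalar curvature plus boundary area functional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the following form of Bol's inequality in every dimension $n\geq2$: Let $g$ be a metric on the closed unit ball which is conformal to the Euclidean metric and has scalar curvature at most $n(n-1)\kappa$. Then its boundary area is at least that of a geodesic ball of equal volume in the space form of curvature $\kappa$, with equality only for that ball. For $n\geq3$ this was known, as far as we are aware, only when $\kappa=0$, by a theorem of Hang, Wang and Yan. The proof compares a conformally natural energy with two volumes of different homogeneity in a weighted scale invariant quotient. We find all minimizers of the quotient and then adjust the weight to the curvature bound. As applications we obtain a sharp Schwarz lemma in terms of volume, the optimal area condition for extending a boundary metric with prescribed scalar curvature, and a Minkowski type inequality.

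{\bf 2020 MSC:} Primary 53C18, 53C21; Secondary 35J61, 46E35, 49Q22.
\end{abstract}

\section{Introduction}

Let $(D,g)$ be a smooth Riemannian disc with area $V$ and boundary length $A$. Extending an argument of Carleman \cite{Carleman}, Beckenbach and Rad\'o \cite{BR} showed that $A^2\geq4\pi V$ if the Gauss curvature is nonpositive. Bol \cite{Bol} proved that if the Gauss curvature is at most $\kappa\in\R$, then
$$A^2\geq4\pi V-\kappa V^2.$$
Bol's inequality is a basic tool in the study of the Liouville equation; see \cite{Bandle,Suzuki,GM}.

Every disc is conformal to the Euclidean one, so in higher dimensions it is natural to consider conformal metrics on the unit ball $B\subset\R^n$. Hang, Wang and Yan \cite{HWY1,HWY2} proved that such a metric satisfies the Euclidean isoperimetric inequality if its scalar curvature is nonpositive. In that case the conformal factor is subharmonic, and the result is a sharp estimate for the Poisson integral. This linear theory was extended to other kernels by S. Chen \cite{SChen} and made quantitative by Frank, Peteranderl and Read \cite{FPR}. Other manifolds were studied in \cite{HWY2,JX,CJR}. In particular, Jin and Xiong \cite{JX} showed that for $n\geq12$ the Euclidean constant fails on every smooth bounded domain with a nonumbilic boundary point, so the restriction to the ball cannot be dropped. A different generalization of Bol's inequality, for $Q$-curvature on $\R^n$, is considered in \cite{LW}.

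Here we ask for the counterpart of Bol's inequality itself: if $g$ is a conformal metric on $\overline B$ with $R_g\leq n(n-1)\kappa$, does it satisfy the isoperimetric inequality of the space form of curvature $\kappa$? For $n\geq3$ and $g=u^{\frac4{n-2}}|dx|^2$, this asks for the sharp relation between $\int_Bu^{\frac{2n}{n-2}}$ and $\int_{\pa B}u^{\frac{2(n-1)}{n-2}}$ among positive solutions of
\begin{equation}\label{eq:sub}
-\Delta u\leq\frac{n(n-2)}4\,\kappa\,u^{\frac{n+2}{n-2}}\quad\hbox{in }B.
\end{equation}
For $\kappa\neq0$ the problem is nonlinear, and for $\kappa>0$ the boundary values do not bound $u$. To our knowledge it has been open for all $n\geq3$ and all $\kappa\neq0$.

We first fix some notation. Let $\omega_k$ be the volume of the unit sphere $S^k$, and let $\M_\kappa$ be the simply connected $n$-dimensional space form of curvature $\kappa$. If $V>0$ and $\kappa V^{2/n}<\omega_n^{2/n}$, then $\M_\kappa$ contains a geodesic ball of volume $V$, whose boundary area we denote by $I_\kappa(V)$. By scaling,
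\begin{equation}\label{eq:scaling}
I_\kappa(V)=V^{\frac{n-1}n}I_{\kappa V^{2/n}}(1).
\end{equation}
Let $\C$ be the set of smooth metrics on $\overline B$ conformal to $|dx|^2$. For $g\in\C$, let $V[g]$ be the volume and $A[g]$ the boundary area, and define $\phi_g>0$ in $B$ by
$$g=\phi_g^2\,g_{\mathbb H},\qquad g_{\mathbb H}=\frac{4|dx|^2}{(1-|x|^2)^2}.$$

The following theorem answers the question. It also shows that only a weighted mean of the scalar curvature matters.

\begin{theorem}\label{thm:bol}
Let $n\geq2$, $\kappa\in\R$ and $g\in\C$. If $\kappa>0$, assume that $V[g]$ is less than the volume of $\M_\kappa$. Then
\begin{equation}\label{eq:bol}
A[g]-I_\kappa(V[g])\geq\frac12\int_B\big(n(n-1)\kappa-R_g\big)\phi_g\,d\mu_g.
\end{equation}
In particular, if $R_g\leq n(n-1)\kappa$, then $A[g]\geq I_\kappa(V[g])$. In either statement, equality holds if and only if $(\overline B,g)$ is isometric to a geodesic ball in $\M_\kappa$.
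\end{theorem}

Our use of two volumes was suggested by the work of X. Chen, Ho and Sun \cite{CHS} on prescribing scalar and mean curvature. They compare the total scalar plus mean curvature with two volumes of different homogeneity in one scale invariant quotient. They determine its minimizer for every choice of weights, and only then adjust the weights until the Lagrange multipliers equal the desired curvatures. We consider a similar quotient for a different energy, in which boundary area takes the place of total mean curvature. Set
\begin{equation}\label{eq:energy}
E[g]=\int_BR_g\phi_g\,d\mu_g+2A[g],\qquad W[g]=\int_B\phi_g\,d\mu_g.
\end{equation}
Our two volumes are $V$ and $W$. For a weight $a\in\R$ we define
$$\Q_a[g]=\frac{E[g]-n(n-1)\,a\,V[g]^{-\frac2n}W[g]}{2V[g]^{\frac{n-1}n}},$$
which does not change when $g$ is multiplied by a positive constant.

\begin{theorem}\label{thm:quotient}
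Let $n\geq2$. If $a<\omega_n^{2/n}$, then $\inf_{\C}\Q_a=I_a(1)$. The infimum is attained, and $g$ is a minimizer if and only if $(\overline B,g)$ is isometric to a geodesic ball in $\M_\kappa$ with $\kappa V[g]^{2/n}=a$. If $a>\omega_n^{2/n}$, then $\inf_\C\Q_a=-\infty$.
\end{theorem}

Theorem \ref{thm:bol} is deduced from Theorem \ref{thm:quotient} in Section \ref{Sect2}. The proof of Theorem \ref{thm:quotient} occupies Sections \ref{Sect3} and \ref{Sect4}. In the half space model $E$ becomes a weighted Dirichlet integral with no boundary term. A continuity argument assigns to each weight a model metric of unit volume. We then compare an arbitrary metric with this model by mass transport.

The transport method is that of Cordero-Erausquin, Nazaret and Villani \cite{CNV}. Translated profiles in a half space were used as targets by Nazaret \cite{Nazaret} and by Maggi and Neumayer \cite{MN}, in connection with the trace inequalities of Escobar \cite{Escobar} and Carlen and Loss \cite{CL}; see also \cite{Neumayer}, and \cite{Nguyen} for power weights. The case $a=0$ of Theorem \ref{thm:quotient} is a known Hardy--Sobolev--Maz'ya inequality, whose extremals were found in \cite{FMS}. The integrals $E$, $V$, $W$ have the exponents of the Gagliardo--Nirenberg inequality of Del Pino and Dolbeault \cite{DD}, and they occur in Case's weighted Yamabe quotient \cite{Case} with $m=1$. The new points are the reduction of the isoperimetric problem to $\Q_a$ and the computation of $\inf\Q_a$ for $a\neq0$.

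Section \ref{Sect5} contains three applications. The first is a Schwarz lemma, which gives the optimal interior bound for solutions of \eqref{eq:sub} in terms of their volume. The second shows that every conformal metric on $\pa B$ of area less than $\omega_{n-1}$ extends with any prescribed scalar curvature $K\leq n(n-1)$, and that $\omega_{n-1}$ is optimal. The third combines Theorem \ref{thm:bol} with the quotient of \cite{CHS} to bound the total mean curvature from below.

\section{Proof of Theorem \ref{thm:bol}}\label{Sect2}

Here we assume Theorem \ref{thm:quotient}. Write $V=V[g]$ and choose the weight $a=\kappa V^{2/n}$. By hypothesis $a<\omega_n^{2/n}$. In view of \eqref{eq:scaling}, the inequality $\Q_a[g]\geq I_a(1)$ reads
$$E[g]-n(n-1)\kappa W[g]\geq2I_\kappa(V).$$
By \eqref{eq:energy} this is \eqref{eq:bol}. Equality holds exactly when $g$ minimizes $\Q_a$, that is, when $(\overline B,g)$ is a geodesic ball in the space form of curvature $aV^{-2/n}=\kappa$.

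If $R_g\leq n(n-1)\kappa$, the right side of \eqref{eq:bol} is nonnegative. Hence $A[g]\geq I_\kappa(V)$, and equality here forces equality in \eqref{eq:bol}. Conversely, both sides of \eqref{eq:bol} vanish for a geodesic ball in $\M_\kappa$. \hfill$\Box$

\section{The energy and the model metrics}\label{Sect3}

Let $\Rp=\{x_n>0\}$ and $e=(0,\dots,0,1)$. The M\"obius map
$$\Psi(x)=\frac{2(x+e)}{|x+e|^2}-e$$
takes $\Rp$ onto $B$, and it satisfies $\Psi^*|dx|^2=4|x+e|^{-4}|dx|^2$ and $\Psi^*g_{\mathbb H}=x_n^{-2}|dx|^2$. In this section and the next we identify $g\in\C$ with
$$\Psi^*g=\rho^2|dx|^2,\qquad\hbox{and we put }v=\rho^{-1}.$$
Since $g$ is smooth on $\overline B$, the function $\rho$ is smooth on $\overline{\Rp}$ and
\begin{equation}\label{eq:decay}
C^{-1}(1+|x|)^{-2}\leq\rho\leq C(1+|x|)^{-2},\qquad|\nabla\rho|\leq C(1+|x|)^{-3}.
\end{equation}
Moreover $\phi_g=x_n\rho$, so that
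$$V[g]=\int_{\Rp}\rho^n,\qquad A[g]=\int_{\pa\Rp}\rho^{n-1},\qquad W[g]=\int_{\Rp}x_n\rho^{n+1}.$$

\begin{lemma}\label{lem:energy}
For every $g\in\C$,
$$E[g]=n(n-1)\int_{\Rp}x_n\rho^{n+1}|\nabla v|^2\,dx<\infty.$$
\end{lemma}

\begin{proof}
By \eqref{eq:decay} the integrand is $O((1+|x|)^{1-2n})$, which is integrable since $n\geq2$. The scalar curvature of $v^{-2}|dx|^2$ is $R_g=(n-1)(2v\Delta v-n|\nabla v|^2)$. Also
$$\Delta(v^{1-n})=-(n-1)v^{-n}\Delta v+n(n-1)v^{-n-1}|\nabla v|^2.$$
Therefore
\begin{equation}\label{eq:R}
R_g\,\rho^{n+1}=-2\Delta(\rho^{n-1})+n(n-1)\rho^{n+1}|\nabla v|^2.
\end{equation}
We multiply \eqref{eq:R} by $x_n$ and integrate over $\Rp\cap\{|x|<L\}$. Green's formula gives
$$\int_{\Rp\cap\{|x|<L\}}x_n\Delta(\rho^{n-1})=\int_{\pa\Rp\cap\{|x|<L\}}\rho^{n-1}+O(L^{1-n}),$$
where the integral over the half sphere is estimated by \eqref{eq:decay}. Letting $L\to\infty$, we obtain
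$$\int_BR_g\phi_g\,d\mu_g=-2A[g]+n(n-1)\int_{\Rp}x_n\rho^{n+1}|\nabla v|^2.\qedhere$$
\end{proof}

Next we describe the models. Let $J_\kappa=\R$ if $\kappa>0$, and $J_\kappa=(-\infty,-\sqrt{-\kappa})$ if $\kappa\leq0$. For $t\in J_\kappa$ the function
$$\sigma_{\kappa,t}(x)=\frac2{\kappa+|x-te|^2}$$
is smooth and positive on $\overline{\Rp}$. We write $g_{\kappa,t}=\sigma_{\kappa,t}^2|dx|^2$.

\begin{lemma}\label{lem:model}
(1) The metric $g_{\kappa,t}$ belongs to $\C$, and $(\overline B,g_{\kappa,t})$ is a geodesic ball in $\M_\kappa$.

(2) For every $a<\omega_n^{2/n}$ there is a unique $t\in J_a$ with $V[g_{a,t}]=1$. For this $t$,
\begin{equation}\label{eq:moment}
\int_{\Rp}\sigma_{a,t}^n\,(x_n-t)\,dx=\frac{I_a(1)}{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
(1) If $\kappa>0$, then $g_{\kappa,t}$ is the metric of $\M_\kappa$ in stereographic coordinates, and $\Rp$ corresponds to a spherical cap. If $\kappa\leq0$, the inversion $z=(x-te)/|x-te|^2$ transforms $g_{\kappa,t}$ into the standard metric $4(1+\kappa|z|^2)^{-2}|dz|^2$ of $\M_\kappa$. It maps $\Rp$ onto a round ball contained in $\{|z|\leq1/|t|\}$, where $1+\kappa|z|^2>0$. Such a round ball is a geodesic ball. In both cases $g_{\kappa,t}$ is the pullback of the metric on a closed geodesic ball by a M\"obius map defined on $\overline B$, so it lies in $\C$.

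(2) The function
$$t\longmapsto V[g_{a,t}]=\int_{\{x_n>-t\}}\Big(\frac2{a+|x|^2}\Big)^ndx$$
is continuous and strictly increasing on $J_a$, and it tends to $0$ as $t\to-\infty$. Consider its limit at the right end of $J_a$. If $a>0$, the limit is $\omega_na^{-n/2}>1$. If $a=0$, the function is a multiple of $|t|^{-n}$, so the limit is infinite. If $a<0$, the limit is the volume of a horoball, which is again infinite. Hence the value $1$ is taken exactly once.

For $\sigma=\sigma_{a,t}$ we have $\pa_n\sigma^{n-1}=-(n-1)\sigma^n(x_n-t)$. Integrating over $\Rp$ gives
$$(n-1)\int_{\Rp}\sigma^n(x_n-t)=A[g_{a,t}].$$
By (1), the right side equals $I_a(1)$.
\end{proof}

\section{Existence and uniqueness of minimizers}\label{Sect4}

We recall the facts from mass transport that we need. Let $F$ and $G$ be probability densities on $\R^n$. By the theorem of Brenier and McCann \cite{Brenier,McCann1}, there is a convex function $\varphi:\R^n\to\R\cup\{+\infty\}$ whose gradient exists $F\,dx$-almost everywhere and pushes $F\,dx$ forward to $G\,dx$. By \cite[Theorem 4.4]{McCann2},
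$$F=G(\nabla\varphi)\det D^2\varphi\qquad F\,dx\hbox{-almost everywhere},$$
where $D^2\varphi$ is the Hessian in the sense of Alexandrov. We write $\Delta\varphi$ for the trace of this Hessian. On an open set where $\varphi$ is finite, $\Delta\varphi$ is bounded above by the distributional Laplacian of $\varphi$, which is a nonnegative measure.

\begin{proposition}\label{prop:transport}
Let $a<\omega_n^{2/n}$, and let $g\in\C$ satisfy $V[g]=1$. Then $\Q_a[g]\geq I_a(1)$. If equality holds, then $(\overline B,g)$ is isometric to a geodesic ball in $\M_a$.
\end{proposition}

\begin{proof}
Let $t$ be given by Lemma \ref{lem:model}(2), and put $\sigma=\sigma_{a,t}$. Take $F=\rho^n$ and $G=\sigma^n$ on $\Rp$, both extended by zero, and let $\varphi$ be as above. Since $\varphi$ is convex and finite almost everywhere in $\Rp$, it is finite and locally Lipschitz in $\Rp$. Set
$$S=\nabla\varphi-te.$$
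The push forward property and \eqref{eq:moment} give
\begin{equation}\label{eq:push}
\int_{\Rp}\rho^n|S|=\int_{\Rp}\sigma^n|x-te|<\infty,\qquad\int_{\Rp}\rho^nS_n=\frac{I_a(1)}{n-1}.
\end{equation}

Almost everywhere in $\Rp$ we have $\nabla\varphi\in\Rp$ and
$$(\det D^2\varphi)^{\frac1n}=\frac\rho{\sigma(\nabla\varphi)}=\frac\rho2\,(a+|S|^2)>0.$$
By the inequality between the arithmetic and geometric means,
\begin{equation}\label{eq:delta}
\delta:=\Delta\varphi-\frac n2\,\rho\,(a+|S|^2)\geq0,
\end{equation}
and $\delta=0$ only where $D^2\varphi$ is a positive multiple of the identity.

Let $\chi\geq0$ be smooth with compact support in $\Rp$. We test the Laplacian of $\varphi$ against $\chi x_n\rho^n$. The gradient of this function has integral zero, so we may replace $\nabla\varphi$ by $S$. Since $\nabla\rho^n=-n\rho^{n+1}\nabla v$, we get
\begin{align*}
\int\chi x_n\rho^n\Delta\varphi&\leq-\int\langle\nabla(\chi x_n\rho^n),S\rangle\\
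&=n\int\chi x_n\rho^{n+1}\langle\nabla v,S\rangle-\int\chi\rho^nS_n-\int x_n\rho^n\langle\nabla\chi,S\rangle.
\end{align*}
All terms are finite because $S$ is locally bounded. Inserting \eqref{eq:delta} and completing the square yields
\begin{align}\label{eq:main}
&\int\chi x_n\rho^n\Big(\delta+\frac n2\,\rho\,|S-\nabla v|^2\Big)\nonumber\\
\leq{}&\frac n2\int\chi x_n\rho^{n+1}\big(|\nabla v|^2-a\big)-\int\chi\rho^nS_n-\int x_n\rho^n\langle\nabla\chi,S\rangle.
\end{align}

Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. We take
$$\chi=\chi_j=\zeta(|x|/j)\big(1-\zeta(jx_n)\big).$$
Then $\chi_j\to1$ and $\nabla\chi_j\to0$ pointwise in $\Rp$, and $x_n|\nabla\chi_j|\leq C$ uniformly in $j$. By \eqref{eq:push} and dominated convergence, the last term of \eqref{eq:main} tends to zero. By Lemma \ref{lem:energy} and \eqref{eq:push}, the other two terms on the right converge to
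$$\frac{E[g]-n(n-1)aW[g]}{2(n-1)}-\frac{I_a(1)}{n-1}=\frac{\Q_a[g]-I_a(1)}{n-1}.$$
Applying Fatou's lemma on the left, we arrive at
\begin{equation}\label{eq:deficit}
\Q_a[g]-I_a(1)\geq(n-1)\int_{\Rp}x_n\rho^n\Big(\delta+\frac n2\,\rho\,|S-\nabla v|^2\Big)\geq0.
\end{equation}

Suppose now that $\Q_a[g]=I_a(1)$. By \eqref{eq:deficit}, $S=\nabla v$ and $\delta=0$ almost everywhere. The first identity shows that $\varphi-v-tx_n$ is constant, so $\varphi$ is smooth in $\Rp$. The second then gives $\pa_i\pa_j\varphi=\lambda\delta_{ij}$ for a smooth function $\lambda$ which is positive almost everywhere. For each $i$ choose $j\neq i$. Then
$$\pa_i\lambda=\pa_i\pa_j\pa_j\varphi=\pa_j(\pa_i\pa_j\varphi)=0.$$
Thus $\lambda$ is a positive constant, and $T(x):=\nabla\varphi(x)=\lambda x+x_0$. Since $T$ pushes $F\,dx$ forward to $G\,dx$, it maps $\overline{\Rp}$ onto itself, and $\rho=\lambda\,\sigma\circ T$. This means $g=T^*g_{a,t}$, and Lemma \ref{lem:model}(1) finishes the proof.
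\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:quotient}.} Let $a<\omega_n^{2/n}$ and $g\in\C$. We apply Proposition \ref{prop:transport} to the metric $V[g]^{-2/n}g$, which has unit volume. It shows that $\Q_a[g]\geq I_a(1)$, and that every minimizer has the stated form.

Conversely, if $(\overline B,g)$ is a geodesic ball in $\M_\kappa$, then $E[g]=n(n-1)\kappa W[g]+2I_\kappa(V[g])$. Hence
\begin{equation}\label{eq:Qmodel}
\Q_a[g]=\frac{2I_\kappa(V[g])+n(n-1)\big(\kappa-aV[g]^{-\frac2n}\big)W[g]}{2V[g]^{\frac{n-1}n}}.
\end{equation}
If $\kappa V[g]^{2/n}=a$, this equals $I_a(1)$ by \eqref{eq:scaling}. Such a metric exists by Lemma \ref{lem:model}.

Finally let $a>\omega_n^{2/n}$, and take $g=g_{1,t}$ with $t\to\infty$. Then $V[g]\to\omega_n$ and $I_1(V[g])\leq\omega_{n-1}$. On the unit ball centered at $te$ we have $\sigma_{1,t}\geq1$ and $x_n\geq t-1$, so $W[g]\to\infty$. By \eqref{eq:Qmodel}, $\Q_a[g]\to-\infty$. \hfill$\Box$

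\section{Applications of the isoperimetric inequality}\label{Sect5}

We return to the coordinates of the unit ball. Let $s_\kappa$ solve $s_\kappa''+\kappa s_\kappa=0$ with $s_\kappa(0)=0$ and $s_\kappa'(0)=1$, and put
$$\tau_\kappa(r)=\frac{s_\kappa(r/2)}{s_\kappa'(r/2)}.$$
Thus $\tau_\kappa(r)$ equals $\tan\frac r2$, $\frac r2$, $\tanh\frac r2$ for $\kappa=1,0,-1$ respectively, and $(\log\tau_\kappa)'=1/s_\kappa$. The next result follows the pattern of the two-dimensional mean value theorems in \cite{Bandle,Suzuki}.

\begin{theorem}\label{thm:schwarz}
Let $n\geq2$, and let $g$ be a smooth conformal metric on the open ball $B$ with $R_g\leq n(n-1)\kappa$. Suppose its volume equals that of a geodesic ball of radius $r$ in $\M_\kappa$, where $r<\pi/\sqrt\kappa$ if $\kappa>0$. Then
$$g\leq\tau_\kappa(r)^2\,g_{\mathbb H}\quad\hbox{in }B,$$
and the constant is optimal.
\end{theorem}

\begin{proof}
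The hypotheses and the conclusion are invariant under M\"obius transformations of $B$, so it suffices to work at the origin. Write $g=b^2|dx|^2$. For $0<s<1$, let $V(s)$ and $A(s)$ be the volume and boundary area of $\{|x|\leq s\}$. Define $r(s)<r$ by
$$V(s)=\omega_{n-1}\int_0^{r(s)}s_\kappa^{n-1}.$$
Theorem \ref{thm:bol} gives $A(s)\geq\omega_{n-1}s_\kappa(r(s))^{n-1}$. By H\"older's inequality,
\begin{align*}
\omega_{n-1}s_\kappa(r(s))^{n-1}r'(s)&=\int_{|x|=s}b^n\\
&\geq\frac{A(s)^{\frac n{n-1}}}{\omega_{n-1}^{1/(n-1)}\,s}\geq\frac{\omega_{n-1}s_\kappa(r(s))^n}s.
\end{align*}
Hence $\tau_\kappa(r(s))/s$ is nondecreasing. Its limit is $b(0)/2$ as $s\to0$, and $\tau_\kappa(r)$ as $s\to1$. This gives $b(0)\leq2\tau_\kappa(r)$, as required.

Equality holds at the origin for $b=2\tau/(1+\kappa\tau^2|x|^2)$ with $\tau=\tau_\kappa(r)$, which represents the geodesic ball of radius $r$.
\end{proof}

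From now on $n\geq3$. For $0<A<\omega_{n-1}$, let $V_-(A)<\omega_n/2<V_+(A)$ be the volumes of the two caps of $S^n$ with boundary area $A$. Between these two volumes $I_1>A$. So Theorem \ref{thm:bol} yields the following alternative for $g\in\C$:
\begin{equation}\label{eq:gap}
R_g\leq n(n-1),\ A[g]\leq A\quad\Longrightarrow\quad V[g]\leq V_-(A)\ \hbox{ or }\ V[g]\geq V_+(A).
\end{equation}
We use it to control the monotone iteration for a Dirichlet problem, whose variational theory goes back to Caffarelli and Spruck \cite{CS}.

\begin{theorem}\label{thm:dirichlet}
Let $\gamma$ be a smooth metric on $\pa B$, conformal to the standard one, with area $A<\omega_{n-1}$.

(1) For every $K\in C^\infty(\overline B)$ with $K\leq n(n-1)$, there is $g\in\C$ with $g|_{\pa B}=\gamma$, $R_g=K$ and $V[g]\leq V_-(A)$.

(2) If $K\equiv n(n-1)$, this metric is unique, and every other $g\in\C$ with $g|_{\pa B}=\gamma$ and $R_g=n(n-1)$ has $V[g]\geq V_+(A)$.

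(3) The constant $\omega_{n-1}$ cannot be replaced by a larger one.
\end{theorem}

\begin{proof}
Put $p=\frac{n+2}{n-2}$ and $c=\frac{n(n-2)}4$, and write $\gamma=\psi^{\frac4{n-2}}g_{S^{n-1}}$. Let $\mathcal S$ be the set of positive $w\in C^\infty(\overline B)$ with
$$-\Delta w\leq cw^p\ \hbox{ in }B,\qquad w\leq\psi\ \hbox{ on }\pa B.$$
Call $w\in\mathcal S$ \emph{small} if $\int_Bw^{p+1}\leq V_-(A)$. By \eqref{eq:gap}, every other element of $\mathcal S$ has $\int_Bw^{p+1}\geq V_+(A)$. Hence along a line segment in $\mathcal S$, either all functions are small or none is.

We first treat $K\equiv n(n-1)$. Let $u_0$ be the harmonic extension of $\psi$. The functions $su_0$, $0<s\leq1$, lie in $\mathcal S$ and are small for $s$ near $0$. So $u_0$ is small. Define
$$-\Delta u_{k+1}=cu_k^p\ \hbox{ in }B,\qquad u_{k+1}=\psi\ \hbox{ on }\pa B.$$
By the maximum principle and induction, $u_k\leq u_{k+1}$ and $-\Delta u_k\leq cu_k^p$. Therefore $w=(1-s)u_k+su_{k+1}$ satisfies $-\Delta w\leq cu_k^p\leq cw^p$ for $0\leq s\leq1$. It follows that every $u_k$ is small. Moreover
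$$\int_B|\nabla(u_{k+1}-u_0)|^2=c\int_Bu_k^p(u_{k+1}-u_0)\leq c\,V_-(A).$$
Thus $u_k$ increases to a weak solution $u\in u_0+H^1_0(B)$ of $-\Delta u=cu^p$, with $u\geq u_0>0$ and $\int_Bu^{p+1}\leq V_-(A)$. By the Brezis--Kato theorem \cite{BK}, $u\in L^q(B)$ for all $q<\infty$. Elliptic regularity then gives $u\in C^\infty(\overline B)$.

For general $K\leq n(n-1)$, the functions $0$ and $u$ are a subsolution and a supersolution of
$$-\Delta w=\frac{n-2}{4(n-1)}Kw^p\ \hbox{ in }B,\qquad w=\psi\ \hbox{ on }\pa B.$$
So there is a classical solution with $0\leq w\leq u$. It is positive by the strong maximum principle, and hence smooth. This proves (1).

Let $\tilde u\not\equiv u$ be another positive solution for $K\equiv n(n-1)$. By induction $\tilde u\geq u_k$ for all $k$, so $\tilde u\geq u$. For $s\geq0$ set $w_s=\tilde u+s(\tilde u-u)$. The convexity of $x\mapsto x^p$ gives
$$-\Delta w_s=c\big(\tilde u^p+s(\tilde u^p-u^p)\big)\leq c\big(\tilde u^p+sp\,\tilde u^{p-1}(\tilde u-u)\big)\leq cw_s^p.$$
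Thus $w_s\in\mathcal S$. Since $w_s$ is not small for large $s$, neither is $w_0=\tilde u$. This proves (2).

For (3), let $\psi$ be constant, and suppose that $u>0$ solves $-\Delta u=cu^p$ with $u=\psi$ on $\pa B$. Then $u>\psi$ in $B$, so $u$ is radial by \cite{GNN}. Uniqueness for the radial initial value problem gives
$$u=\Big(\frac{2\tau}{1+\tau^2|x|^2}\Big)^{\frac{n-2}2}$$
for some $\tau>0$. Hence $\psi\leq1$, that is, $A\leq\omega_{n-1}$.
\end{proof}

Our last application uses the quotient of \cite{CHS} with constant coefficients. Let $h_g$ be the average of the principal curvatures of $\pa B$. Escobar \cite[Theorem 3.3]{Escobar} showed that on the ball this quotient is minimized by spherical caps. The correspondence between weights and caps is worked out in \cite[Section 2]{ChenSun}. The result is that for every cap $\Sigma\subset S^n$ of radius $r\in(0,\frac\pi2)$ and every $g\in\C$,
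\begin{align}\label{eq:escobar}
&\int_BR_g\,d\mu_g+2(n-1)\int_{\pa B}h_g\,d\sigma_g\nonumber\\
\geq{}&n(n-1)|\Sigma|^{\frac2n}V[g]^{\frac{n-2}n}+2(n-1)\cot r\,|\pa\Sigma|^{\frac1{n-1}}A[g]^{\frac{n-2}{n-1}}.
\end{align}

\begin{theorem}\label{thm:minkowski}
Let $g\in\C$ satisfy $R_g\leq n(n-1)$, $V[g]\leq\omega_n/2$ and $A[g]=\omega_{n-1}\sin^{n-1}r$ with $r\in(0,\frac\pi2)$. Then
$$\int_{\pa B}h_g\,d\sigma_g\geq A[g]\cot r,$$
with equality if and only if $(\overline B,g)$ is isometric to the cap of radius $r$ in $S^n$.
\end{theorem}

\begin{proof}
Apply \eqref{eq:escobar} with the cap $\Sigma$ of radius $r$, for which $|\pa\Sigma|=A[g]$ and $|\Sigma|=V_-(A[g])$. Since $\int_BR_g\,d\mu_g\leq n(n-1)V[g]$, we obtain
$$\int_{\pa B}h_g\,d\sigma_g-A[g]\cot r\geq\frac n2V[g]^{\frac{n-2}n}\Big(|\Sigma|^{\frac2n}-V[g]^{\frac2n}\Big).$$
By \eqref{eq:gap} and $V[g]\leq\omega_n/2$, we have $V[g]\leq|\Sigma|$. So the right side is nonnegative.

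If equality holds, then $V[g]=|\Sigma|$, and hence $A[g]=I_1(V[g])$. By Theorem \ref{thm:bol}, $(\overline B,g)$ is isometric to $\Sigma$. Conversely, the boundary of $\Sigma$ has mean curvature $\cot r$.
\end{proof}

\end{document}
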